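\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Disc}{\mathbb D}
\newcommand{\mm}{\mathsf m}
\newcommand{\sm}{\mathsf s}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sech}{sech}

\title{Existence of the Blandford--Znajek monopole\\ on slowly rotating Kerr manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Blandford--Znajek monopole exists as a solution of the nonlinear force-free equations outside every sufficiently slowly rotating Kerr black hole. The field is magnetically dominated, extends from the event horizon to infinity, and crosses both light surfaces smoothly. The power it extracts from the black hole is $\frac{2\pi}{3}\Omega_H^2\big(1+\frac{8}{45}(67-6\pi^2)\eps^2+O(\eps^{5/2})\big)$, where $\eps=M\Omega_H$.

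We reduce the system to a scalar equation for the zero-weight component and solve this by an energy estimate along a line of complex radii. No matching of expansions is needed.
\end{abstract}

\section{Introduction}

This paper concerns steady, force-free electromagnetic fields outside a Kerr black hole. Such a field is a $2$-form $F$ for which
\begin{align}
dF&=0, & F_{\alpha\beta}J^\beta&=0, & J^\beta&=\nabla_\alpha F^{\beta\alpha}. \label{eFF}
\end{align}
It is magnetically dominated if $F_{\alpha\beta}F^{\alpha\beta}>0$. For $0<a<M$, the Kerr metric is
\[
ds^2=-\frac{\Delta}{\rho^2}(dt-a\sin^2\theta\,d\phi)^2+\rho^2\Big(\frac{dr^2}{\Delta}+d\theta^2\Big)+\frac{\sin^2\theta}{\rho^2}\big((r^2+a^2)d\phi-a\,dt\big)^2,
\]
with $\Delta=r^2-2Mr+a^2$ and $\rho^2=r^2+a^2\cos^2\theta$. The exterior is $r>r_+$, where $r_+$ is the larger root of $\Delta$. The horizon has angular velocity $\Omega_H=a/(r_+^2+a^2)$, and our small parameter is
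\[
\eps=M\Omega_H=a/(2r_+).
\]

The question comes from astrophysics. Equations \eqref{eFF} model a plasma of negligible inertia. Blandford and Znajek \cite{BZ} proposed that such a plasma steadily removes rotational energy from a black hole, and this is now the leading explanation of relativistic jets. Their basic example, the monopole, was given as the first terms of a formal series in $a$. We prove that there is a true solution behind this series.

Stationary, axisymmetric fields are sought in the form
\begin{equation}
F=d\psi\wedge\eta+\frac{I(\psi)\rho^2}{\Delta\sin\theta}\,dr\wedge d\theta,\qquad \eta=d\phi-\Omega(\psi)\,dt. \label{eAnsatz}
\end{equation}
The level sets of $\psi(r,\theta)$ are the field lines, $\Omega$ is their angular velocity, and $2\pi I$ is the current they enclose. We use the following standard fact (\cite[section 7.4]{GJ}, \cite[section 2.1]{Armas}). In the exterior and off the axis, if $\psi,\Omega,I$ are smooth and $d\psi\ne0$, then \eqref{eAnsatz} solves \eqref{eFF} exactly when the stream equation holds:
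\begin{equation}
\nabla_\alpha(|\eta|^2\nabla^\alpha\psi)+\Omega'\langle dt,\eta\rangle|d\psi|^2+\frac{II'}{\Delta\sin^2\theta}=0. \label{eStream}
\end{equation}
Its whole principal part vanishes on the light surfaces, where $|\eta|^2=0$. The functions $\Omega$ and $I$ are unknowns, to be chosen so that $\psi$ is regular there.

Our main result is the following.

\begin{theorem}[Existence of the monopole]
\label{tExistence}
There is an $\eps_0>0$ such that, if $0<\eps<\eps_0$, then there is a field of the form \eqref{eAnsatz} with these properties.
\begin{enumerate}
\item[(i)] On the union of the exterior and the future event horizon, $F$ is continuous and in $H^1_{\mathrm{loc}}$, and it is smooth off the axis. It solves \eqref{eFF}, with $J\in L^2_{\mathrm{loc}}$.
\item[(ii)] The function $\psi$ is odd and strictly increasing in $\cos\theta$, and it equals $\pm1$ on the axis. Every field line runs from the horizon to infinity. Off the axis, each one meets $\{|\eta|^2=0\}$ exactly twice and carries energy outwards, $I\Omega>0$.
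\item[(iii)] Uniformly in the exterior, $\rho^4F_{\alpha\beta}F^{\alpha\beta}=2+O(\eps^{3/2})$, so $F$ is magnetically dominated. As $r\to\infty$, $\psi=\psi_\infty(\theta)+O(r^{-4/3})$.
\end{enumerate}
\end{theorem}

The equator consists of field lines, so multiplying $F$ by the sign of $\cos\theta$ gives the split monopole, which has an equatorial current sheet and no magnetic charge. We also justify the formal series to second order. Let $f_{BZ}$ be the solution of
\begin{equation}
\big(x^2(1-x)f_{BZ}'\big)'-6f_{BZ}=-8x(1+x) \label{eBZode}
\end{equation}
which is bounded on $(0,1)$.

\begin{theorem}[Shape of the field and extracted power]
\label{tExpansion}
Uniformly in the exterior, this solution satisfies
\begin{align*}
\psi&=\cos\theta-\eps^2f_{BZ}(r_+/r)\sin^2\theta\cos\theta+O(\eps^{5/2}),\\
\Omega&=\tfrac12\Omega_H\big(1+\tfrac19(67-6\pi^2)\eps^2(1-\psi^2)+O(\eps^{5/2})\big),\\
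I&=\Omega\,(1-\psi^2)\big(1+O(\eps^{5/2})\big).
\end{align*}
The outward flux of energy through each sphere of constant $r$ is
\[
2\pi\int_{-1}^1I\Omega\,d\psi=\frac{2\pi}{3}\Omega_H^2\Big(1+\frac{8}{45}(67-6\pi^2)\eps^2+O(\eps^{5/2})\Big).
\]
\end{theorem}

To our knowledge, previous work on this solution has been formal or numerical. The coefficients in theorem \ref{tExpansion} were found formally in \cite{BZ} and by Tanabe and Nagataki \cite{TN} (see also \cite{TNM}). What is new is the existence of the solution and the control of the errors. In \cite{TN}, the fourth-order term of $\psi$ was seen to grow as $r\to\infty$. Grignani, Harmark, and Orselli \cite{GHO} then argued that the monopole does not exist for small $a$, because the $1/r$ tail of $f_{BZ}$ is incompatible with \eqref{eStream} at infinity. Armas, Cai, Comp\`ere, Garfinkle, and Gralla \cite{Armas} removed the formal inconsistency with an extra expansion at the scale of the outer light surface, where they solved the equations numerically. This was continued to higher order in \cite{Camilloni}, where terms that are not analytic in $a$ enter the power. The absence of a $1/r$ term in (iii) is consistent with this resolution.

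In \cite[section 2.2]{Armas}, it is conjectured that there is, up to normalization, a unique solution which is finite on the exterior and the future horizon, has bounded $\psi$, and radiates outwards. Theorem \ref{tExistence} proves the existence part of this conjecture for slow rotation. We prove uniqueness only in a small ball of a function space (theorem \ref{tFixed}). We make no claim about rapid rotation, stability, or higher regularity on the axis. Numerical solutions at finite spin appear in \cite{Komissarov,TNM,CKP}. In flat space, there is Michel's explicit monopole \cite{Michel}. The explicit Kerr solutions of \cite{MD,BGJ} have $F_{\alpha\beta}F^{\alpha\beta}=0$.

The difficulty is that $a\to0$ is a singular limit. The inner light surface lies within $O(\eps^2M)$ of the horizon and touches it at the poles. The outer one is close to the cylinder $r\sin\theta=2M/\eps$, so it comes in from infinity, and beyond it the rotation is never a small perturbation. The positions of both surfaces depend on the solution.

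Parts of the proof resemble Blue's treatment of the Maxwell field on the Schwarzschild manifold \cite{Blue}. There, the zero-weight component is controlled through the scalar equation of Price \cite{Price} and Fackerell and Ipser \cite{FI}, without a spherical harmonic decomposition, and it controls the rest of the field. Blue calls this spin reduction. Derivatives which cannot be obtained by commutation are then read off from the equations. We make a similar reduction of the nonlinear system \eqref{eFF}. The conditions on the extreme components at the horizon \cite{Znajek} and at infinity express $\Omega$ and $I$ through the zero-weight component, by a known formula (\cite{Penna}, \cite[(4.2)]{Armas}). This leaves a closed scalar equation, whose linearization at $a=0$ is the static case of the equation in \cite{Blue}.

The main step is to take the energy on the line $\operatorname{Re}r=r_+/2$, for functions which are holomorphic to its right. The horizon and both light surfaces lie inside this half-plane, and the equation is elliptic on its boundary. The motion of the light surfaces then costs no derivatives. Passing around a critical layer in the complex plane is a classical device in hydrodynamic stability \cite{Lin}, and our variable $1-r_+/r$ is the one in Leaver's series for the Schwarzschild manifold \cite{Leaver}.

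Section \ref{sNotation} fixes coordinates and norms. Section \ref{sEnergies} contains the spin reduction and the linear estimates. In section \ref{sFinite}, we solve the nonlinear equation and prove parts (i) and (ii) of theorem \ref{tExistence}. Part (iii) is proved in section \ref{sFar}, and theorem \ref{tExpansion} in appendix \ref{sSecond}.

\section{Notation}
\label{sNotation}

We rescale so that $r_+=1$, which gives $a=2\eps$. Throughout, $\eps$ is small. Constants in $\lesssim$ and $O(\cdot)$ are independent of $\eps$ and of position.

\subsection{Coordinates and field components}

Let $x=1/r$, $z=1-x$, $\mu=\cos\theta$, $Z=1-\mu^2$, and
\begin{align*}
\nu&=z(1-a^2x), & V&=x^4\Delta=x^2\nu, & R&=x^2\rho^2=1+a^2x^2\mu^2,\\
P&=1-a\Omega Z, & Q&=\Omega-a(1-a\Omega)x^2, & K&=VP^2-ZQ^2.
\end{align*}
From the inverse metric, $\rho^2|\eta|^2=K/(VZ)$ and $\rho^2|d\psi|^2=V\psi_x^2+Z\psi_\mu^2$. The zero-weight component we use is the radial magnetic flux density $b=F(\partial_\mu,\partial_\phi)=\psi_\mu$. We also set
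\[
A=ZbQ/R,\qquad g=P^2/R,\qquad \omega=\Omega/\eps.
\]
For the principal null vectors $l_\pm=\Delta^{-1}((r^2+a^2)\partial_t+a\partial_\phi)\pm\partial_r$, the extreme components $F(\partial_\mu,l_\pm)$ are $\pm\rho^2(I\mp A)/(\Delta Z)$. In ingoing coordinates, $dt_*=dt+(r^2+a^2)dr/\Delta$ and $d\phi_*=d\phi+a\,dr/\Delta$, we have
\begin{equation}
F=d\psi\wedge(d\phi_*-\Omega\,dt_*)+\frac{\rho^2(I+A)}{\Delta Z}\,d\mu\wedge dr. \label{eIngoing}
\end{equation}
Since $\frac12F_{\alpha\beta}F^{\alpha\beta}=|d\psi|^2|\eta|^2+I^2/(\Delta Z)$,
\begin{equation}
\tfrac12\rho^4F_{\alpha\beta}F^{\alpha\beta}=P^2b^2+\frac{K\psi_x^2}{Z}+\frac{R^2(I^2-A^2)}{VZ}. \label{eInvariant}
\end{equation}

From now on, the independent variables are $x$ and $y=\psi\in[-1,1]$, as in the von Mises transformation. The unknown is $w(x,y)$, where
\[
\mu=\tanh n,\qquad n=\artanh y+w.
\]
With $S=1-y^2$, $h=(1+Sw_y)^{-1}$, and $u=1/n_y=Sh$,
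\begin{equation}
Z=\frac{S}{(\cosh w+y\sinh w)^2},\qquad b=\frac1{\mu_y}=\frac uZ=h(\cosh w+y\sinh w)^2. \label{eZb}
\end{equation}
The derivative $\psi_x$ at fixed $\mu$ equals $-uw_x$. We write $f_0$ and $f_1$ for the values of a function $f(x,y)$ at infinity, $x=0$, and at the horizon, $x=1$. We put $W=w-w_0$ and $X=x\partial_x$. ``Odd'' always refers to $y$.

The half-plane $\operatorname{Re}r>1/2$ is the disc $\Disc=\{|z|<1\}$. The horizon is its centre, and infinity is the boundary point $z=1$. On the boundary, we write $z=e^{i\vt}$ with $0<\vt<2\pi$, and we set $\tau=\log\tan(\vt/4)$ and $T=\partial_\tau$. There,
\begin{equation}
|x|=2\sin(\vt/2)=2\sech\tau,\qquad x^2=-z|x|^2,\qquad T=|x|\partial_\vt,\qquad X=e^{-i\vt/2}T. \label{eCircle}
\end{equation}
The outer light surface will be near $x=\delta$, and $|K|$ will be close to $\lambda^2$ on the circle, where
\[
\delta=\eps\sqrt S,\qquad \lambda^2=|x|^2+\delta^2.
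\]

\subsection{Norms}

Let $|\cdot|_p$ be the norm of $L^p((0,2\pi),d\vt)$. For fixed $y\in(-1,1)$, define
\begin{align*}
N_y(f)^2&=|f|_2^2+|\lambda f_\vt|_2^2+S|\lambda(Tf)_\vt|_2^2,\\
M_y(c)&=|c|_\infty+|\lambda^{1/2}c_\vt|_2+\sqrt S\big(|Tc|_\infty+|\lambda^{1/2}(Tc)_\vt|_2\big).
\end{align*}
These norms decrease as $|y|$ increases, and each changes by a bounded factor over $|y|\le1/2$. For functions of $(\vt,y)$, set
\[
\|f\|^2=\int_{-1}^1N_y(f)^2\,dy,\qquad M_*(c)=\operatorname*{ess\,sup}_yM_y(c).
\]

We call $f$ holomorphic if, for almost every $y$, its negative Fourier coefficients vanish. If also $f_\vt\in L^2(0,2\pi)$, the Riemann--Lebesgue lemma excludes a jump at $\vt=0$. Then $f(\cdot,y)$ is continuous on $\overline\Disc$, and $f_0,f_1$ are defined. By Hardy's inequality, $(f-f_0)/x$ lies in the Hardy space $H^2(\Disc)$, with
\begin{equation}
|(f-f_0)/x|_2\lesssim|f_\vt|_2. \label{eHardyx}
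\end{equation}
If $N_y(Xf)$ is finite as well, then $(Xf)_0=0$, because $x^{-1}Xf\in L^2$.

Let $\cX$ be the complex Banach space of odd, holomorphic $w$, and $\cY$ that of odd, holomorphic $\ell$ with $\ell_0=\ell_1=0$, with the norms
\[
\|w\|_\cX=\|w_y\|+\|Sw_{yy}\|+\|\sqrt S\,Tw_y\|+\|T^2w\|,\qquad \|\ell\|_\cY=\|\ell/(S\lambda^2)\|.
\]
For odd functions of $y$, we use
\begin{equation}
\int|f|^2\lesssim\int S^2|f_y|^2,\qquad \int S|f|^2\lesssim\int S^3|f_y|^2,\qquad 6\int S^2|f|^2\le\int S^3|f_y|^2. \label{eHardyy}
\end{equation}
The first two are Hardy inequalities. The third holds because the Gegenbauer operator $-S^{-2}\partial_yS^3\partial_y$ has eigenvalues $k(k+5)$, and $k=0$ corresponds to the constants.

\begin{lemma}[Products]
\label{lProducts}
We have
\[
N_y(cf)\lesssim M_y(c)N_y(f),\qquad M_y(cc')\lesssim M_y(c)M_y(c'),\qquad M_y(f)\lesssim\delta^{-1/2}N_y(f).
\]
The functions $e^{\pm i\vt/2}$, $\delta^2/\lambda^2$, $x\delta/\lambda^2$, and $x^2/\lambda^2$ have $M_*\lesssim1$. If $f$ is holomorphic and $f^\sharp$ is one of $f,f_0,f_1$, then
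\begin{equation}
\|\delta^2\lambda^{-2}f^\sharp\|\lesssim\|f\|,\qquad \|x\delta^2\lambda^{-2}f^\sharp\|\lesssim\eps\|f\|. \label{eTraces}
\end{equation}
\end{lemma}
\begin{proof}
Since $|\lambda_\vt|\le1$, integrating $(\lambda|f|^2)_\vt$ gives $|\lambda^{1/2}f|_\infty\lesssim|f|_2+|\lambda f_\vt|_2$. Applying this to $f$ and $Tf$,
\[
|\lambda^{1/2}f|_\infty+\sqrt S|\lambda^{1/2}Tf|_\infty\lesssim N_y(f).
\]
The first three estimates follow from the Leibniz rule and $\lambda\ge\delta$. Each listed function $c$ is bounded and has $|c_\vt|+|(Tc)_\vt|\lesssim1+\delta/\lambda^2$, so $M_y(c)\lesssim1$. This gives \eqref{eTraces} for $f^\sharp=f$. For the traces, we use $|f_0|+|f_1|\lesssim\delta^{-1/2}N_y(f)$ and the direct estimates $N_y(\lambda^{-2})\lesssim\delta^{-3/2}$ and $N_y(x\lambda^{-2})\lesssim\delta^{-1/2}$.
\end{proof}

We use $D$ to denote any one of
\begin{equation}
w,\quad w_y,\quad Sw_{yy},\quad Xw,\quad X^2w,\quad \sqrt S\,Xw_y. \label{eList}
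\end{equation}

\begin{lemma}[Sobolev estimates]
\label{lSobolev}
Let $w\in\cX$ and $\sigma=\eps^{-1/2}\|w\|_\cX$. Then $w$ and $Sw_y$ are continuous on $\overline\Disc\times[-1,1]$, and
\[
\|D\|\lesssim\|w\|_\cX,\qquad M_*(w)+M_*(Sw_y)+M_*(\sqrt S\,Xw)\lesssim\sigma,\qquad \|(Xw)^2\|\lesssim\sigma\|w\|_\cX.
\]
\end{lemma}
\begin{proof}
Integrate from $y=0$, where $w$ vanishes. By the monotonicity of $N_y$ and the Cauchy--Schwarz inequality,
\[
N_y(w)\lesssim\|w\|_\cX,\qquad N_y(Xw)^2\lesssim\log(2/S)\|w\|_\cX^2.
\]
This bounds $\|D\|$. With $M_y\lesssim\eps^{-1/2}S^{-1/4}N_y$, it also bounds $M_*(\sqrt SXw)$ and gives
\[
N_y((Xw)^2)\lesssim S^{-1/4}\log(2/S)\,\sigma\|w\|_\cX,
\]
which is square integrable. For $c=w$ or $Sw_y$,
\[
\int\big(M_y(c)+M_y(c_y)\big)dy\lesssim\Big(\int\delta^{-1}dy\Big)^{1/2}(\|c\|+\|c_y\|)\lesssim\sigma.
\]
Integrating $c_y$ from a point of $[-\frac12,\frac12]$ and averaging over that point gives the continuity and $M_*(c)\lesssim\sigma$.
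\end{proof}

The next lemma takes the place of the regularity condition at the outer light surface.

\begin{lemma}[Division lemma]
\label{lDivision}
Fix $y$. If $c$ is a constant and $f+c\lambda^{-2}\in H^2(\Disc)$, then $N_y(f+c\lambda^{-2})\lesssim N_y(f)$.
\end{lemma}
\begin{proof}
The function $\lambda^{-2}$ is real, $|\lambda^{-2}|_2\gtrsim\delta^{-3/2}$, and its mean is $O(\delta^{-1})$. Since $\delta$ is small, its projection onto the negative Fourier modes has $L^2$ norm $\gtrsim\delta^{-3/2}$. The projections of $f$ and $c\lambda^{-2}$ cancel, so $N_y(c\lambda^{-2})\lesssim|c|\delta^{-3/2}\lesssim|f|_2$.
\end{proof}

\section{Control of the zero-weight component}
\label{sEnergies}

\subsection{Spin reduction}

For a function $k(x,n,\Omega)$, let
\[
\cD[k]=\frac\nu R\Big(2(X-1)(ku\,Xw)-\partial_y\big(ku^2(Xw)^2\big)-k_nu\,(Xw)^2\Big).
\]
Here $X$ and $\partial_y$ are total derivatives, whereas $k_n$, and $g_\mu$ below, are taken at fixed $x$ and $\Omega$.

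\begin{lemma}
\label{lReduction}
For smooth $w,\Omega,I$ with $n_y>0$, on $0<x<1$, $|y|<1$, the stream equation is equivalent to
\begin{equation}
\partial_y(A^2-I^2)-\cD[ZQ^2/R]+\cD[Vg]-\frac{VZ}{R}\big(\partial_y(b^2g)+bg_\mu\big)=0. \label{eReduced}
\end{equation}
\end{lemma}
\begin{proof}
For given $\Omega$ and $I$, \eqref{eStream} is the Euler--Lagrange equation of
\[
\int\Big(|\eta|^2|d\psi|^2-\frac{I^2}{\Delta Z}\Big)\rho^2\,dr\,d\mu=\int L\,dx\,dy,\qquad
L=\frac KR\frac{n_x^2}{n_y}+\frac{g}{Zn_y}-\frac1V\Big(\frac{Q^2}{Rn_y}+RI^2n_y\Big).
\]
Compactly supported variations of $\psi$ and $n$ correspond to one another, so we may compute $(V/R)(\partial_xL_{n_x}+\partial_yL_{n_y}-L_n)$. The first term of $L$ gives $\cD[K/R]$, and $K/R=Vg-ZQ^2/R$. Since $u=Zb$, $\partial_yZ=Z_n/u$, and $g_n=Zg_\mu$, the second gives $V/R$ times
\[
-\partial_y(Zb^2g)-Zb\,(g/Z)_n=-Z\big(\partial_y(b^2g)+bg_\mu\big).
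\]
The derivatives of the third term with respect to $n_y$ and $n$ are $R(A^2-I^2)/V$ and $(\partial_yR)(A^2-I^2)/V$. It therefore gives $\partial_y(A^2-I^2)$.
\end{proof}

By \eqref{eIngoing}, regularity at the horizon requires $I=-A_1$. At infinity, we impose the outgoing condition $I=A_0$. Solving these two conditions, we define
\begin{equation}
\Omega=\frac{a\,h_1}{R_1h_0+(1+a^2)h_1},\qquad I=Sh_0\Omega. \label{eOmega}
\end{equation}
With these substitutions, the left side of \eqref{eReduced} depends on $w$ alone. We call it $\ell(w)$, and we have to solve $\ell(w)=0$.

We will see that the main part of $\ell(w)$ is $2\cP w$, where
\begin{align*}
\cP w&=x^2z\,\cA w-\eps^2z^2\,\cB W,\\
\cA w&=S\partial_x(x^2zw_x)+\partial_y(S^2w_y)-2Sw,\\
\cB W&=S^2x^2\partial_x(zW_x)+\partial_y(S^3W_y).
\end{align*}
To first order, $b-1$ equals $\Phi=-(Sw)_y$. When $a=0$, differentiating $\cA w=0$ in $y$ gives
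\[
\partial_{r_*}^2\Phi+r^{-2}(1-2M/r)\Delta_{S^2}\Phi=0,
\]
with $r_*$ the tortoise coordinate. This is the static form of the zero-weight equation in \cite{Blue}. The operator $\cB$ dominates beyond the outer light surface, so it must be kept. It matters only near $x=0$, and we have chosen its factors of $z$ to make the energy below positive.

By lemmas \ref{lProducts} and \ref{lSobolev}, $\cP$ is bounded from $\cX$ to $\cY$. On the circle, \eqref{eCircle} gives
\begin{equation}
\begin{gathered}
-z^{-2}\cP w=|x|^2\cA w+\eps^2\cB W,\\
\partial_xx^2z\partial_x=\partial_\vt|x|^2\partial_\vt+i|x|^2\partial_\vt,\qquad x^2\partial_xz\partial_x=|x|^2\partial_\vt^2.
\end{gathered}
\label{eOnCircle}
\end{equation}

\subsection{The energy on the circle}

Let $\cE$ be the Hilbert space of odd, holomorphic functions with finite energy
\[
\|w\|_\cE^2=\iint\Big(S\lambda^2|w_\vt|^2+S|w|^2+S^2|w_y|^2+\eps^2S^3\frac{|W_y|^2}{|x|^2}\Big)d\vt\,dy.
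\]
On it, define the bounded form
\[
B(w,v)=\iint\Big(S\lambda^2w_\vt\bar v_\vt-iS|x|^2w_\vt\bar v+2Sw\bar v+S^2w_y\bar v_y+\eps^2S^3\frac{W_y\,\overline{(v-v_0)_y}}{|x|^2}\Big)d\vt\,dy.
\]
Since $|x|\le2$, we have $|x|^2|w_\vt||w|\le\frac34|x|^2|w_\vt|^2+\frac43|w|^2$. Thus,
\begin{equation}
\operatorname{Re}B(w,w)\ge\tfrac14\|w\|_\cE^2. \label{eCoercive}
\end{equation}

For the rest of this section, $\ell\in\cY$ is given, $G=-\ell/(z^2S\lambda^2)$, and
\[
\|f\|_\flat^2=\iint\frac{\lambda^2}{|x|^2}|f|^2\,d\vt\,dy=\iint\frac{\lambda^2}{|x|}|f|^2\,d\tau\,dy.
\]
Note that $\|f\|^2=\iint|f|^2d\vt\,dy+\|Tf\|_\flat^2+\|\sqrt S\,T^2f\|_\flat^2$. Since $G$ vanishes at $x=0$, Hardy's inequality in $\vt$ gives
\begin{equation}
\|G\|_\flat+\|TG\|_\flat+\|\sqrt S\,T^2G\|_\flat\lesssim\|\ell\|_\cY. \label{eG}
\end{equation}

\begin{lemma}[Weak solutions]
\label{lWeak}
There is a $w\in\cE$ with $\|w\|_\cE\lesssim\|\ell\|_\cY$ such that $\cP w=\ell$ in $\Disc$, in the following sense. The equation holds after integration against any $\chi\in C^\infty([-1,1])$, with one $\partial_y$ moved onto $\chi$ and no boundary terms.
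\end{lemma}
\begin{proof}
The function $x+\delta z=1-(1-\delta)z$ has no zero in $\overline\Disc$, and its modulus is comparable to $\lambda$ on the circle. Since $\ell_0=\ell_1=0$, we can write $\ell=xz(x+\delta z)\tilde\ell$, with $\tilde\ell(\cdot,y)\in H^2(\Disc)$ and $|\tilde\ell|\lesssim S\lambda|G|/|x|$. Set
\[
\Lambda(v)=\iint\tilde\ell\,\Big(\delta\,\overline{(v-v_0)/x}-\bar v\Big)d\vt\,dy.
\]
By \eqref{eHardyx} and \eqref{eG}, $|\Lambda(v)|\lesssim\|\ell\|_\cY\|v\|_\cE$. The Lax--Milgram theorem gives a $w$ with the stated bound and $B(w,\cdot)=\Lambda$.

By parity, it is enough to consider real, odd $\chi$. With $\partial_y$ moved onto $\chi$, the functions
\[
\alpha(z)=\int(\cA w-\tilde\ell)\chi\,dy,\qquad \beta(z)=\int(\eps^2x^{-1}\cB W+\delta\tilde\ell)\chi\,dy
\]
are holomorphic in $\Disc$. For a polynomial $p(z)$, let $[\alpha,p]=2\pi\sum_k\hat\alpha(k)\overline{\hat p(k)}$, where hats denote Taylor coefficients. Then
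\[
0=\Lambda(\chi p)-B(w,\chi p)=[\alpha,p]+[\beta,(p-p_0)/x].
\]
To see the second equality, note that the terms without $x$ derivatives agree by Parseval's identity. For those with $x$ derivatives, integrate by parts in \eqref{eOnCircle}, first for the Taylor polynomials of $w$, which converge in $H^1(d\vt)$.

Take $p=z^k$, so that $(p-p_0)/x=-(1+\dots+z^{k-1})$. We find $\hat\alpha(k)=\sum_{j<k}\hat\beta(j)$ for all $k\ge0$, which says $x\alpha=z\beta$. Hence $\int(\cP w-\ell)\chi\,dy=xz(x\alpha-z\beta)=0$.
\end{proof}

After integration against $\chi$, each term of the equation is a polynomial times a derivative of an $H^2(\Disc)$ function. We may therefore take boundary values as distributions. By \eqref{eOnCircle}, on $\mathbb R_\tau\times[-1,1]$,
\begin{equation}
\partial_y\big(\lambda^2S^2w_y-q\big)+S\lambda^2T^2w+Se\,Tw-2S|x|^2w=S\lambda^2G, \label{eBoundaryPDE}
\end{equation}
where $q(y)=\eps^2S^3\partial_yw_0$ and $e=(|x|^2-\delta^2)\cos(\vt/2)+i|x|^3$. Test functions need not vanish at $y=\pm1$. By dilation in $y$ and mollification, we may test with any $v$ which has compact support in $\tau$ and has $\sqrt Sv,\sqrt STv,Sv_y\in L^2$.

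\subsection{Higher derivatives}

We commute with $T$, which annihilates $q$. We then use the equation to recover the $y$ derivatives, with better weights at the axis than the energy provides.

\begin{lemma}
\label{lInverse}
The operator $\cP:\cX\to\cY$ is invertible, and $\|\cP^{-1}\ell\|_\cX\lesssim\|\ell\|_\cY$.
\end{lemma}
\begin{proof}
Let $w$ be given by lemma \ref{lWeak}.

\emph{Derivatives along the circle.} We claim that
\begin{equation}
\|ST^jw_y\|_\flat+\|\sqrt S\,T^{j+1}w\|_\flat\lesssim\|\ell\|_\cY,\qquad j=1,2,3. \label{eTangential}
\end{equation}
For $i\ge1$, we have $|T^i\lambda^2|\lesssim|x|^2$, and for $i\ge0$, $|T^ie|\lesssim\lambda^2$. Applying $T^j$ to \eqref{eBoundaryPDE} shows that $v=T^jw$ satisfies
\[
\partial_y(\lambda^2S^2v_y)+T(S\lambda^2Tv)=\partial_y(\lambda^2SE_1)+T(\lambda^2\sqrt SE_2),
\]
where
\[
|E_1|\lesssim\frac{|x|^2}{\lambda^2}\sum_{i<j}S|T^iw_y|,\qquad
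|E_2|\lesssim\sqrt S\Big(\frac{|x|^2}{\lambda^2}|w|+\sum_{1\le i\le j}|T^iw|+\sum_{i<j}|T^iG|\Big).
\]
Testing with $v$ times the square of a cutoff in $\tau$ gives, for each integer $k$,
\[
\iint_{|\tau-k|\le1}\lambda^2(S^2|v_y|^2+S|Tv|^2)\,d\tau\,dy\lesssim\iint_{|\tau-k|\le2}\lambda^2(|E_1|^2+|E_2|^2+S|v|^2)\,d\tau\,dy.
\]
This is justified inductively by first replacing the last $T$ with a difference quotient. We multiply by $\cosh k$, which is comparable to $1/|x|$, and sum. The left side of \eqref{eTangential} is then bounded by $\|E_1\|_\flat+\|E_2\|_\flat+\|\sqrt ST^jw\|_\flat$. The terms in $w$ and $w_y$ are controlled by the energy because they carry the factor $|x|^2/\lambda^2$. The energy also controls $\|\sqrt STw\|_\flat$. The other terms are controlled by \eqref{eG} and by the previous cases of \eqref{eTangential}. This proves the claim.

Since $\lambda^2=|x|^2+\eps^2S$, the first two inequalities in \eqref{eHardyy} give $\|T^jw\|_\flat\lesssim\|ST^jw_y\|_\flat$ and $\iint|w|^2d\vt\,dy\lesssim\|w\|_\cE^2$. Therefore,
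\begin{equation}
\|w\|+\|Tw\|+\|T^2w\|\lesssim\|\ell\|_\cY. \label{eTw}
\end{equation}

\emph{Angular derivatives.} By \eqref{eTw} and lemma \ref{lProducts}, equation \eqref{eBoundaryPDE} reads
\[
\partial_y(\lambda^2S^2w_y-q)=S\lambda^2E,\qquad \|E\|\lesssim\|\ell\|_\cY,
\]
and the bracket vanishes at $y=\pm1$. By parity, we may take $y\ge0$. With primes denoting values at $y'$,
\begin{equation}
w_y=f+\frac{q}{S^2\lambda^2},\qquad f=-\frac1{S^2}\int_y^1S'\frac{\lambda'^2}{\lambda^2}E'\,dy'. \label{eIntegrated}
\end{equation}
The factor $c=\lambda'^2/\lambda^2\le1$ satisfies $\lambda c\le\lambda'$, $\lambda|Tc|\lesssim\lambda'$, and $\lambda|c_\vt|+\lambda|(Tc)_\vt|\lesssim1$. Hence $N_y(cE')\lesssim(S/S')^{1/2}N_{y'}(E')$, and
\[
N_y(f)\lesssim\frac1{1-y}\int_y^1N_{y'}(E')\,dy'.
\]
Since $w_y$ is holomorphic, the division lemma gives $N_y(w_y)\lesssim N_y(f)$. Hardy's averaging inequality now gives $\|w_y\|\lesssim\|\ell\|_\cY$.

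We have $\int zw_y\,d\vt=0$ and $\int z\lambda^{-2}d\vt>0$. Thus \eqref{eIntegrated} expresses $q$ in terms of $f$, so $q$ is locally absolutely continuous. Differentiating,
\[
Sw_{yy}=E+2y\Big(2+\frac{\delta^2}{\lambda^2}\Big)w_y+\frac{q_y}{S\lambda^2}.
\]
A second use of the division lemma bounds $\|Sw_{yy}\|$. Finally, $\|\sqrt STw_y\|\lesssim\|w_y\|+\|ST^3w_y\|_\flat$. Hence $\|w\|_\cX\lesssim\|\ell\|_\cY$.

\emph{Injectivity.} Let $w\in\cX$ and $\cP w=0$. By \eqref{eHardyx}, $w\in\cE$. Since $x^2\cA w=\eps^2z\cB W$, the function $\cA w$ vanishes at $z=0$ and so has mean zero on the circle. Multiply $\cA w+\eps^2|x|^{-2}\cB W=0$ by $\bar W$ and integrate. In the first term, $\bar W$ may be replaced by $\bar w$, so integration by parts gives $B(w,w)=0$. The boundary terms at $x=0$ and $y=\pm1$ tend to zero along sequences, since they are integrable after division by $|x|$ and $S$ respectively, by \eqref{eHardyx} and \eqref{eHardyy}. From \eqref{eCoercive}, $w=0$.
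\end{proof}

\section{Existence and regularity at finite radius}
\label{sFinite}

We now show that $\cN(w)=\ell(w)-2\cP w$ is a small perturbation. The one delicate point is that the $y$ derivatives of the traces at infinity are controlled only through \eqref{eTraces}. We must check that they always come with a factor of $\delta^2$.

\begin{lemma}
\label{lNonlinear}
There is a $c_*>0$ such that $\cN$ is a holomorphic map from $\{\|w\|_\cX<c_*\eps^{1/2}\}$ to $\cY$. With $\sigma=\eps^{-1/2}\|w\|_\cX$,
\[
\|\cN(0)\|_\cY\lesssim\eps^2,\qquad \|d\cN(w)\|_{\cX\to\cY}\lesssim\eps+\sigma.
\]
\end{lemma}
\begin{proof}
We write $\mm$ for any coefficient with $M_*\lesssim1$ and $\sm$ for any with $M_*\lesssim\sigma+\eps^2$. Each one below is a convergent power series in $a$, $w$, $Sw_y$, $\sqrt SXw$, and their traces, in the Banach algebra defined by $M_*$. By lemma \ref{lSobolev}, it depends holomorphically on $w$ while $\sigma$ is below a fixed constant. We write $D^\sharp$ for a member of \eqref{eList} or one of its traces, and we suppress finite sums. From \eqref{eZb} and \eqref{eOmega},
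\begin{equation}
\begin{gathered}
h,\ b,\ Z/S,\ \omega=1+\sm,\qquad h_y=\mm D,\qquad Xh=\sqrt S\,\mm D,\qquad u_y=\mm+S\mm D,\\
b_y=-(Sw)_{yy}+\sm D,\qquad \omega_y=\eps^2\mm+\mm D^\sharp.
\end{gathered}
\label{eRules}
\end{equation}
We claim that $\cN(w)/S$ is a sum of terms of the types
\begin{gather}
\eps^2x^2\mm,\qquad \eps^2\delta^2\mm, \label{eTypeA}\\
x^2\sm D,\qquad \delta^2\sm D^\sharp,\qquad x\delta^2\mm D^\sharp,\qquad x^2\mm(Xw)^2,\qquad \delta^2\mm(Xw)^2. \label{eTypeB}
\end{gather}
We write $\equiv$ for equality up to $S$ times such terms, and we treat the four terms of \eqref{eReduced} in turn.

For the first, $(Q/R)^2=\eps^2(\omega^2+x^2\kappa)$, where $\kappa$ is an analytic function of $x,\mu,\omega,a$. Since $h-h_0=-hh_0SW_y$,
\begin{equation}
A^2-I^2=-\eps^2S^3\,\omega^2hh_0(h+h_0)\,W_y+\eps^2x^2S^2h^2\kappa. \label{eAI}
\end{equation}
The factor $\omega^2hh_0(h+h_0)$ is $2+\sm$. Its $y$ derivative is $\eps^2\mm+\mm D^\sharp$, and this is multiplied by $\eps^2S^3W_y=S\delta^2\sm$. The $y$ derivative of the last term of \eqref{eAI} is $S(\eps^2x^2\mm+x^2\delta^2\mm D^\sharp)$. Since $\eps^2\partial_y(S^3W_y)=S\delta^2\mm D^\sharp$ and $z^2=1+x\mm$,
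\[
\partial_y(A^2-I^2)\equiv-2\eps^2z^2\partial_y(S^3W_y).
\]

For the second and third, we expand
\begin{multline}
\frac{R}{\nu S}\cD[k]=2kh(X-1)Xw+2h(Xk)Xw+2k(Xh)Xw-2kh^2S(Xw)(Xw_y)\\
-\big(h^2S\partial_yk+2khu_y+hk_n\big)(Xw)^2. \label{eDexpanded}
\end{multline}
Since $\sqrt SXw=\sm$, the third and fourth terms on the right have the form $k\,\sm D$. Likewise, $ku_y(Xw)^2=k\,\mm(Xw)^2+k\,\sm D$. If $k=ZQ^2/R$, then, using $Sn_y=1/h$,
\begin{equation}
k=\delta^2(1+\sm+x^2\mm),\quad k_n=\delta^2\mm,\quad Xk=\delta^2(x^2\mm+\mm Xw),\quad S\partial_yk=\delta^2(\mm+S\mm\omega_y). \label{ek}
\end{equation}
Since $\nu/R=1+x\mm$, it follows that
\[
\cD[ZQ^2/R]\equiv2S\delta^2(X-1)Xw\equiv2\eps^2z^2S^2x^2\partial_x(zw_x).
\]
Next, $g=1+\eps^2\mm$, $g_\mu=\eps^2\mm$, and $\partial g/\partial\omega=\delta^2\mm$. So, if $k=Vg$, then $k-x^2z$ and $k_n$ have the form $\eps^2x^2\mm$, and
\[
Xk=X(x^2z)+\eps^2x^2(\mm+\mm Xw),\qquad S\partial_yk=x^2(\eps^2\mm+S\delta^2\mm\omega_y).
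\]
Since $\nu/R=z+\eps^2\mm$, we obtain $\cD[Vg]\equiv2x^2zS\partial_x(x^2zw_x)$.

For the fourth term, the same facts about $g$ and \eqref{eRules} give
\[
-\frac{VZ}{R}\big(\partial_y(b^2g)+bg_\mu\big)\equiv2x^2zS(Sw)_{yy}=2x^2z\big(\partial_y(S^2w_y)-2Sw\big).
\]
With the signs in \eqref{eReduced}, the four leading parts add up to $2\cP w$, which proves the claim.

The function $\ell(w)$ is odd and holomorphic. It vanishes at $x=1$, where $\nu=0$ and $A^2=I^2$. It vanishes at $x=0$, where $V=Xw=X^2w=0$ and $A=I$. Hence $\cN(w)\in\cY$.

After division by $\lambda^2$, the terms \eqref{eTypeA} have norm $O(\eps^2)$. By lemmas \ref{lProducts} and \ref{lSobolev}, the terms \eqref{eTypeB} have norm $O((\eps+\sigma)\|w\|_\cX)$. We apply Cauchy's estimate about $w$, with radius a small multiple of $\eps^{1/2}$ for the former and radius $\|w\|_\cX+\eps^{3/2}$ for the latter. This bounds $d\cN(w)$.
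\end{proof}

\begin{theorem}
\label{tFixed}
There is a $c>0$ such that, for small $\eps$, the equation $\ell(w)=0$ has exactly one solution with $\|w\|_\cX\le c\eps^{1/2}$. It is real for real $x$, and $\|w\|_\cX\lesssim\eps^2$.
\end{theorem}
\begin{proof}
By lemmas \ref{lInverse} and \ref{lNonlinear}, for small $c$, the map $w\mapsto-\frac12\cP^{-1}\cN(w)$ has Lipschitz constant at most $1/2$ on this ball, and it moves $0$ by $O(\eps^2)$. It therefore has a unique fixed point, which has norm $O(\eps^2)$. The equation and the norm are preserved by $w\mapsto\overline{w(\bar x,y)}$, so uniqueness gives the reality.
\end{proof}

From now on, $w$ is this solution, so $\sigma\lesssim\eps^{3/2}$. The proof of lemma \ref{lNonlinear} shows that the last two terms of \eqref{eReduced} have sum $VSH$, with $H$ holomorphic and $\|H\|\lesssim\eps^2$. Let
\[
\Psi(y)=\eps^2+\delta^{-1/2}\Big(N_y(H)+\sum_DN_y(D)\Big).
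\]
Then, on $\overline\Disc$ and for almost every $y$,
\begin{equation}
|w|+|Sw_y|+\sqrt S|Xw|\lesssim\eps^{3/2},\qquad |H|+|D|+|\omega_y|\lesssim\Psi, \label{ePointwise}
\end{equation}
and, by the Cauchy--Schwarz inequality,
\begin{equation}
\int\Psi\,dy+\Big(\int S\Psi^2dy\Big)^{1/2}\lesssim\eps^{3/2}. \label{ePsi}
\end{equation}

\begin{proof}[Proof of theorem \ref{tExistence}(i) and (ii)]
Since $\mu_y=1/b=1+O(\eps^{3/2})$, the map $y\mapsto\mu$ is an odd $C^1$ diffeomorphism of $[-1,1]$ for each $x\in[0,1]$. Its inverse defines $\psi$. We define $\Omega$ and $I$ by \eqref{eOmega}. Both are positive for $|y|<1$.

\emph{The light surfaces.} Fix $|y|<1$. On the circle, by \eqref{ek},
\[
K=x^2z-\delta^2z^2+O(\eps^2|x|^2+\eps^{3/2}\delta^2+|x|\delta^2)=-z^2\lambda^2(1+O(\eps)).
\]
By the argument principle, $K$ has two zeros in $\Disc$, counted with multiplicity. It is negative at $x=0$ and $x=1$ and positive at $x=1/2$. Thus, the zeros are simple and lie in $(0,1)$, which proves (ii). At both zeros, $V=O(\delta^2)$, so one has $x=O(\delta)$ and the other has $z=O(\delta^2)$. At these points,
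\[
K_\Omega=-2aZVP-2Z(1+a^2x^2)Q
\]
equals $-2\eps Z(1+O(\eps))$ and $2\eps Z(1+O(\eps))$ respectively.

\emph{Smoothness off the axis.} We have $L_{n_y}=-R(\gamma K+I^2)/V$, where $\gamma=u^2(Vw_x^2+1/Z)/R^2$. Thus, for almost every $y$, equation \eqref{eReduced} has the form
\begin{equation}
2u\gamma K\,w_{yy}-\gamma K_\Omega\,\Omega_y-(I^2)_y=\Gamma(x,y,\Omega,w,w_x,w_y,w_{xx},w_{xy}), \label{eSolved}
\end{equation}
with $\Gamma$ analytic. Since $ZVw_x^2=O(\eps^3)$, $\gamma$ has no zero in $\Disc$ and is positive for real $x$.

Suppose that $\Omega$, $w$, and $w_y$ are $C^k$ in $y\in(-1,1)$, the last two with values in the holomorphic functions on $\Disc$. We know this for $k=0$. The zeros of $K$ are then $C^k$ in $y$. Evaluating \eqref{eSolved} at them gives two linear equations for $\Omega_y$ and $(I^2)_y$. They are independent, since $\gamma K_\Omega$ has opposite signs at the two zeros. Hence $\Omega_y$ and $(I^2)_y$ are $C^k$. We then solve \eqref{eSolved} for $w_{yy}$ on circles enclosing both zeros, and Cauchy's formula shows that $w_{yy}$ is $C^k$ throughout $\Disc$. Since $\Omega$, $I$, and $w_y$ are locally absolutely continuous, induction shows that they are smooth.

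By lemma \ref{lReduction}, $F$ solves \eqref{eFF} in the exterior off the axis. Since $I+A$ is holomorphic and vanishes at $x=1$, \eqref{eIngoing} shows that $F$ is smooth across the horizon there.

\emph{The axis.} Since $d\psi=b\,d\mu+Zbx^2w_x\,dr$, formula \eqref{eIngoing} expresses $F$ through the smooth forms $d\mu\wedge d\phi_*$, $Zd\phi_*$, $d\mu$, $dr$, and $dt_*$. Up to smooth factors, the coefficients are products of
\[
b,\qquad w_x,\qquad \Omega,\qquad \frac{I+A}{zZ}=\frac SZ\,\frac{\Omega h_0+hQ/R}{z}.
\]
These are holomorphic in $\Disc$ and continuous up to $y=\pm1$. By \eqref{ePointwise} and Cauchy's estimates, their $y$ derivatives are $O(1+\Psi)$ on compact subsets of $\Disc$. The squared gradient of an axisymmetric function $f$ on the sphere is $Zf_\mu^2$, so their gradients are locally square integrable by \eqref{ePsi}. Since the axis has codimension two, $F\in C^0\cap H^1_{\mathrm{loc}}$. In particular, neither $dF$ nor $J$ has a part supported on the axis, and \eqref{eFF} holds across it.
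\end{proof}

\section{Decay beyond the outer light surface}
\label{sFar}

The norm of $\cX$ gives $W=O(|x|^{1/2})$ on each field line. This does not control \eqref{eInvariant}, whose last term is divided by $V\sim x^2$. We improve the rate with a weighted energy estimate.

\begin{lemma}
\label{lDecay}
For $0<x\le1$ and $j=0,1,2$,
\[
\|SX^jW(x,\cdot)\|_{L^2(dy)}\lesssim\eps^{-1/2}x^2,\qquad S|w_x|\lesssim x^{1/3}.
\]
\end{lemma}
\begin{proof}
We first show that $\|SW\|_{L^2(dy)}\lesssim\eps^{-1/2}|x|^2$ on the circle. For $|x|\ge\eps$, this follows from \eqref{ePointwise}. By reality, it remains to consider the arc $\tau<0$, $|x|\le2\eps$, where $|x|$ is comparable to $\exp\tau$.

On this arc, multiply \eqref{eReduced} by $-R/(2\eps^2\nu)$. The functions $R/\nu$, $\exp(-i\vt/2)$, $h$, $\omega$, and $ZQ^2/(R\delta^2)$ are all $1+O(\eps)$, and $\partial_yR=O(\eps^2|x|^2)$. Using \eqref{eAI}, the definition of $\cD$, and \eqref{ePointwise}, and keeping the divergence form, we find
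\begin{equation}
\partial_y(S^3W_y)+S^2(T^2-T)W=\partial_y(S^{3/2}E_1)+T(SE_2)+\sqrt S(E_3+E_4), \label{eFar}
\end{equation}
where now
\[
|E_1|+|E_2|+|E_3|\lesssim\eps\big(S^{3/2}|W_y|+S|TW|\big),\qquad |E_4|\lesssim\eps^{-2}|x|^2\sqrt S\,\Psi.
\]
Here $E_4$ collects $VSH$, the last term of \eqref{eAI}, and the term in $\partial_yR$. In the terms quadratic in $Xw$, one factor of $\sqrt SXw$ has been bounded by \eqref{ePointwise}.

Let $\chi(\tau)$ be a cutoff on this arc which is $1$ for $|x|\le\eps$ and has $|\chi'|\lesssim1$. Fix $\tau_*$ at which $|x|\le\eps$. For large $N$, let $\varphi=-2\tau-\frac12|\tau-\tau_*|$ when $\tau\ge-N$, and extend $\varphi$ as a constant to $\tau\le-N$. Since $w\in\cE$, the quantity
\[
U^2=\iint\chi^2\exp(2\varphi)\big(S^3|W_y|^2+S^2|TW|^2\big)d\tau\,dy
\]
is finite. Multiply \eqref{eFar} by $-\chi^2\exp(2\varphi)\bar W$, integrate by parts, and take the real part. There are no boundary terms, by \eqref{ePointwise} and because $W\to0$ as $\tau\to-\infty$. Apart from a term in $\chi'$, the left side gives
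\[
U^2+\iint\chi^2\exp(2\varphi)(2\varphi'+1)S^2\operatorname{Re}(\bar W\,TW)\,d\tau\,dy\ge\Big(1-\frac2{\sqrt6}\Big)U^2,
\]
where we have used $|2\varphi'+1|\le4$ and the last inequality in \eqref{eHardyy}.

By \eqref{eHardyy}, the terms in $E_1,E_2,E_3$ which do not contain $\chi'$ are $O(\eps U^2)$. On the support of $\chi'$, $\exp(\varphi)|W|\lesssim\eps^{-2}\eps^{3/2}$, so all terms containing $\chi'$ are $O(\eps^{-1/2}U)$. Since $|x|^4\exp(2\varphi)\lesssim\exp(-|\tau-\tau_*|)$, the same is true of the term in $E_4$, by \eqref{eHardyy} and \eqref{ePsi}. Hence $U\lesssim\eps^{-1/2}$. The Sobolev inequality on $[\tau_*-1,\tau_*]$ gives the claimed bound at $\tau_*$.

For $s>0$, the function $SW/(x+s)^2$ is holomorphic with values in $L^2(dy)$ and continuous on $\overline\Disc$, where $|x+s|\ge|x|$. We apply the maximum principle and let $s\to0$, which extends the bound to $\Disc$. For $0<x\le1$, the disc of radius $x/2$ about $x$ lies in $\Disc$. Cauchy's estimates give the first assertion, and also
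\begin{equation}
|Xw|+S|Xw_y|\lesssim\eps^{3/2},\qquad 0<x\le1. \label{eCauchy}
\end{equation}
Finally, $f=SXw$ vanishes at $y=\pm1$, so
\[
|f|^3\le3\sup_y|f_y|\int|f|^2dy\lesssim\eps^{3/2}\eps^{-1}x^4.
\]
This gives the second assertion.
\end{proof}

\begin{proof}[Proof of theorem \ref{tExistence}(iii)]
Let $0<x<1$. Since $|\psi_x|\lesssim S|w_x|\lesssim x^{1/3}$, we have $\psi=\psi_\infty+O(r^{-4/3})$.

From \eqref{eDexpanded}, \eqref{ek}, \eqref{ePointwise}, and \eqref{eCauchy},
\[
|\cD[ZQ^2/R]|\lesssim\nu S\delta^2\big(|X^2w|+|Xw|+S|Xw|^2\Psi\big).
\]
Since $S|w_x|\lesssim1$, equation \eqref{eReduced} gives
\[
|\partial_y(A^2-I^2)|\lesssim VS\Big(\Psi+\eps^2x^{-2}S\big(|X^2w|+|Xw|\big)\Big).
\]
By \eqref{ePsi} and lemma \ref{lDecay}, the integral of the large bracket in $y$ is $O(\eps^{3/2})$. We integrate from the nearer pole, where $A=I=0$, and obtain $|A^2-I^2|\lesssim\eps^{3/2}VS$. In addition,
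\[
|K|\psi_x^2/Z\lesssim S(Xw)^2+\eps^2S^2w_x^2\lesssim\eps^2,\qquad P^2b^2=1+O(\eps^{3/2}).
\]
Substituting these estimates into \eqref{eInvariant} completes the proof.
\end{proof}

\appendix
\section{Analysis of the second-order term}
\label{sSecond}

We first record what we need about $f_{BZ}$, which, up to normalization, is the function found in \cite{BZ}. The homogeneous form of \eqref{eBZode} has the solutions
\[
p=\frac{4-3x}{x^3},\qquad \tilde p=\sum_{k\ge1}\Big(\frac4{k+3}-\frac3{k+2}\Big)x^k=-p\log z-\frac4{x^2}+\frac1x+\frac16,
\]
and $x^2z(p\tilde p'-\tilde pp')=1$. With $s(x)=8x(1+x)$,
\[
f_{BZ}=p\int_0^x\tilde ps\,dx'+\tilde p\int_x^1ps\,dx'.
\]
Near $x=1$, the logarithmic terms combine into $p\int_1^xps\log(z/z')\,dx'$, which is holomorphic, as the substitution $z'=\xi z$ shows. The only other finite singular point of \eqref{eBZode} is $x=0$, so $f_{BZ}$ is holomorphic off $(-\infty,0]$. Near $0$, the formula gives $f_{BZ}=x(\alpha(x)+x\beta(x)\log x)$ with $\alpha$ and $\beta$ holomorphic. Thus, $M_*(x^{-1}X^jf_{BZ})\lesssim1$ for $j\le2$. At the horizon,
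\begin{equation}
f_{BZ}(1)=\int_0^1\tilde ps\,dx=8\sum_{k\ge1}\Big(\frac4{(k+3)^2}-\frac3{(k+2)^2}+\frac1{(k+2)(k+3)}\Big)=\frac29(6\pi^2-49). \label{efOne}
\end{equation}

\begin{proof}[Proof of theorem \ref{tExpansion}]
At $w=0$, we have $h=b=1$, $\mu=y$, and $\omega=2/(2+a^2+a^2y^2)$. Consequently, $\kappa=-4(1-x^2)+\eps^2\mm$ and $g_\mu=8\eps^2y(1-x^2)+\eps^4\mm$, with errors which keep their form when differentiated in $y$. Substituting into \eqref{eReduced},
\[
\cN(0)=\ell(0)=16\eps^2Sy\,x^2(1-x^2)(1-z)+\eps^4Sx^2\mm.
\]
Let $w^*=\eps^2f_{BZ}(x)\,y\in\cX$. By \eqref{eBZode}, $2x^2z\cA w^*$ cancels the first term on the right. Moreover, $w_0^*=0$ and $\eps^2\cB w^*=\eps^2Sx\delta^2\mm$. By \eqref{eTraces}, $\|2\cP w^*+\cN(0)\|_\cY\lesssim\eps^3$. By lemma \ref{lNonlinear}, $\|\cN(w)-\cN(0)\|_\cY\lesssim\eps^3$. Lemma \ref{lInverse} therefore gives $\|w-w^*\|_\cX\lesssim\eps^3$, and lemma \ref{lSobolev} gives
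\[
w=\eps^2f_{BZ}\,y+O(\eps^{5/2}),\qquad h=1-\eps^2Sf_{BZ}+O(\eps^{5/2}).
\]
Since $\mu=y+Sw+O(w^2)$, the expansion of $\psi$ follows. Since $f_{BZ}(0)=0$, so does that of $I$. By \eqref{eOmega},
\[
\frac{\Omega_H}{\Omega}=1+\frac{R_1h_0}{(1+a^2)h_1}=2-\eps^2S\big(4-f_{BZ}(1)\big)+O(\eps^{5/2}),
\]
and $4-f_{BZ}(1)=\frac29(67-6\pi^2)$ by \eqref{efOne}. This gives the expansion of $\Omega$.

From \eqref{eAnsatz}, $F_{t\mu}=\Omega\psi_\mu$ and $F^{r\mu}=-I/\rho^2$. The energy flux is therefore
\[
-\iint F^{r\mu}F_{t\mu}\,\rho^2\,d\mu\,d\phi=2\pi\int_{-1}^1I\Omega\,dy.
\]
Since $\int S\,dy=4/3$ and $\int S^2dy=16/15$, the stated formula follows.
\end{proof}

\end{document}
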